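\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumitem}
\setenumerate[1]{label={\arabic*)}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\DeclareMathOperator{\Ber}{Ber}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\one}{\mathbf{1}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\kb}{\overline{k}}
\newcommand{\Alt}{\mathfrak{A}}
\newcommand{\Sym}{\mathfrak{S}}

\begin{document}
\title{Noether's problem for alternating groups in characteristic two}
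\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Noether's problem, alternating groups, Artin--Schreier theory, cross-ratios}

\begin{abstract}
Over any field of characteristic two, we prove that the invariants of the
alternating group permuting $n$ variables form a rational field. For even $n$ we
prove the same for the alternating and symmetric groups acting on the field of
cross-ratios. The proofs rest on a determinantal normal form of the general
polynomial in which Berlekamp's discriminant is a coordinate.
\end{abstract}
\maketitle

\section*{Introduction}

Let $k$ be a field and let a subgroup $\Gamma$ of the symmetric group $\Sym_n$
act on $L_n=k(x_1,\dots,x_n)$ by permuting the variables. Noether's problem
\cite{Noe} asks whether $L_n^\Gamma$ is rational, that is, purely transcendental
over $k$. For $\Gamma=\Sym_n$ the elementary symmetric functions give the
answer. This paper deals with the next case, the alternating group $\Alt_n$,
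when $k$ has characteristic two.

The field $L_n^{\Alt_n}$ is a quadratic extension of $L_n^{\Sym_n}$, whose
nature depends on the characteristic. If $2\neq0$ in $k$, it is obtained by
extracting a square root of the discriminant. If $2=0$, it is the
Artin--Schreier extension attached to Berlekamp's discriminant \cite{Ber}, which
for a polynomial $P$ with roots $r_1,\dots,r_n$ is
\[
\Ber(P)=\sum_{i<l}\frac{r_ir_l}{(r_i+r_l)^2}.
\]

Noether's problem for $\Alt_n$ is classical when $n\le4$, and Maeda \cite{Mae}
solved it for $n=5$ over every field. Mestre \cite{Mes} constructed pencils of
polynomials of odd degree along which the discriminant is constant modulo
squares. Using them, Plans \cite{Pla} reduced the problem over $\mathbb{Q}$ for
odd $n$ to the one for $n-1$. In characteristic two some further small cases are
accessible through exceptional isomorphisms such as
$\Alt_8\simeq\GL_4(\mathbb{F}_2)$. We know of no published solution in this
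characteristic for general $n$.

There is a projective form of the problem, studied by Tsunogai \cite{Tsu}, in
which $L_n$ is replaced by the field of cross-ratios $K_n=L_n^{\PGL_2}$. Over
$\mathbb{C}$ the rationality of $K_n^{\Sym_n}$, the function field of the moduli
space of binary forms, is due to Katsylo and Bogomolov (see \cite{BK}). For
$n\ge5$, Reichstein \cite{Rei} and Nghiem--Reichstein \cite{NR} showed that
$L_n^\Gamma$ is rational over $K_n^\Gamma$ exactly when $\Gamma$ has an orbit of
odd length. So for even $n$ the rationality of $L_n^{\Alt_n}$ does not formally
give even the stable rationality of $K_n^{\Alt_n}$, and a separate argument is
needed.

For a finite group $\Pi$ we write $k(\Pi)$ for the field of invariants of the
regular representation. We prove the following.

\begin{mainthm}\label{A}
Let $k$ be a field of characteristic two.
\begin{enumerate}
\item For every $n\ge2$ the field $L_n^{\Alt_n}$ is rational over $k$.
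\item For every even $n\ge4$ the fields $K_n^{\Alt_n}$ and $K_n^{\Sym_n}$ are
rational over $k$.
\item If $n\ge3$ and $\Pi$ is a central extension of $\Alt_n$ by a finite
$2$-group, for instance the Schur double cover, then $k(\Pi)$ is rational over
$k$.
\end{enumerate}
\end{mainthm}

For odd $n\ge5$, assertion 1) and the result of \cite{Rei,NR} show that
$K_n^{\Alt_n}$ is stably rational.

Let us describe the method. An Artin--Schreier extension $\theta^2+\theta=b$ of
a rational field is rational as soon as $b$ belongs to a system of coordinates.
We therefore look for coordinates on the space of polynomials which include
$\Ber$. Put $m=\lceil n/2\rceil$ and $h=\lfloor n/2\rfloor$. Take distinct
nonzero $z_1,\dots,z_h$, put $z_m=0$ if $n$ is odd, and take arbitrary
$a_1,\dots,a_m$. Let $M(x)$ be the symmetric $m\times m$ matrix with
\[
M(x)_{jj}=z_jx^2+x+a_j,\qquad M(x)_{jl}=\frac1{z_j+z_l}\quad(j\ne l).
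\]
Its determinant $P_{z,a}(x)$ has degree $n$. For example, if $n=4$ then
\[
P_{z,a}(x)=(z_1x^2+x+a_1)(z_2x^2+x+a_2)+\frac1{(z_1+z_2)^2}.
\]
Let $\cU$ be the variety of those $(z,a)$ for which $P_{z,a}$ is separable. The
group $\Sym_h$ acts freely on it by permuting the pairs $(z_j,a_j)$, $j\le h$.
Let $\cP$ be the space of separable binary forms of degree $n$ up to scalars.

\begin{mainthm}\label{B}
In characteristic two, $\cU$ is nonempty, the map $(z,a)\mapsto P_{z,a}$ induces
an open immersion $\cU/\Sym_h\to\cP$, and
\[
\Ber(P_{z,a})=z_1a_1+\dots+z_ma_m.
\]
\end{mainthm}

Assertion 1) of Theorem~\ref{A} follows at once. To prove Theorem~\ref{B} we
recover the $z_j$ from $P_{z,a}$ as the eigenvalues of the matrix with
off-diagonal entries $1/(r_i+r_l)$. Up to signs this is the matrix used by
Mestre, and it is also the Calogero--Moser matrix of particles at rest. Pairs of
matrices whose commutator differs from the identity by a matrix of rank one,
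their normal form, and the idea of diagonalizing either member of the pair come
from the theory of Calogero--Moser systems \cite{KKS,Wil}.

For assertion 2) we use the method of slices. Our chart singles out the point
$\infty\in\PP^1$, so one would expect only a Borel subgroup of $\PGL_2$ to act on
it by simple formulas. In fact a larger, nonreduced subgroup scheme $H$ does. We
construct an equivariant rational map from $\cP$ to $H\backslash\PGL_2\simeq\PP^1$
and compute the invariants of $H$ on a fibre. No such map exists with a Borel
subgroup in place of $H$ when $n\ge6$ is even. Characteristic two is essential
throughout, and we prove nothing in other characteristics.

Section~\ref{sec:not} fixes the notation. Section~\ref{sec:pre} contains
elementary facts on discriminants, matrices and invariants. In
Section~\ref{sec:chart} we prove Theorem~\ref{B} and deduce Theorem~\ref{A}, 1)
and 3). Section~\ref{sec:cross} is devoted to Theorem~\ref{A}, 2).

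\section{Notation and terminology}\label{sec:not}

From now on $k$ has characteristic two, and $\kb$ is an algebraic closure.
Points of schemes are $\kb$-points unless otherwise stated.

Let $\Conf_n\subset(\PP^1)^n$ be the space of $n$ distinct ordered points. For
$\Gamma\subset\Sym_n$ put $Y_\Gamma=\Conf_n/\Gamma$, so that
$k(Y_\Gamma)=L_n^\Gamma$ and $Y_{\Sym_n}=\cP$. A polynomial of degree $n$ is
identified with its homogenization. The group $G=\PGL_2$ acts on the right on
$\cP$ by
\[
(P\cdot g)(x,y)=P(\alpha x+\beta y,\gamma x+\delta y),\qquad
g=\begin{pmatrix}\alpha&\beta\\ \gamma&\delta\end{pmatrix},
\]
and compatibly on every $Y_\Gamma$. We have $K_n^\Gamma=k(Y_\Gamma)^G$.
Invariants of group schemes are taken in the scheme-theoretic sense: a rational
function is invariant if its pullbacks by the action and by the projection
agree.

We write $I$ for an identity matrix, $\one$ for a column of ones and
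$J=\one\one^T$. Note that $u^Tu=(\one^Tu)^2$ for every column $u$. For a square
matrix $N$ we put
\[
\sigma_2(N)=\sum_{i<l}(N_{ii}N_{ll}+N_{il}N_{li}).
\]
This is a coefficient of the characteristic polynomial, so it is invariant under
conjugation. The elementary symmetric functions and the power sums of a tuple
$w$ are $e_i(w)$ and $p_i(w)$. If $p_1(w)=0$, then $p_2(w)=0$ and
$p_3(w)=e_3(w)$.

\section{Preliminaries}\label{sec:pre}

\subsection{Berlekamp's discriminant}

\begin{lem}[\cite{Ber}]\label{lem:ber}
Over the open subset of $\cP$ of forms with no root at $\infty$, the double
cover $Y_{\Alt_n}\to\cP$ is given by $\theta^2+\theta=\Ber(P)$.
\end{lem}

\begin{proof}
Put $\theta=\sum_{i<l}x_i/(x_i+x_l)$. An adjacent transposition sends $\theta$
to $\theta+1$, and $\theta^2+\theta=\sum_{i<l}x_ix_l/(x_i+x_l)^2$.
\end{proof}

\subsection{Some results on matrices}

\begin{lem}\label{lem:S}
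Let $r_1,\dots,r_n\in\kb$ be the roots of a separable polynomial $P$. Put
$X=\diag(r_i)$, and let $S$ be the matrix with $S_{ii}=0$ and
$S_{il}=1/(r_i+r_l)$ for $i\ne l$.
\begin{enumerate}
\item We have $XS+SX=I+J$ and $\sigma_2(XS)=\Ber(P)$.
\item We have $\det(tI+S)=t^{n-2h}f(t)^2$, with $f$ monic of degree
$h=\lfloor n/2\rfloor$.
\item An eigenvalue of $S$ of algebraic multiplicity at most two has a
one-dimensional eigenspace.
\end{enumerate}
\end{lem}

\begin{proof}
Assertion 1) is immediate. The matrix $S$ is alternating, so its principal
minors of odd size vanish. Thus only powers of $t$ congruent to $n$ modulo $2$
occur in $\det(tI+S)$, which gives 2).

For 3), suppose that the eigenspace $E$ has dimension two. It is then a
generalized eigenspace of the symmetric matrix $S$, so the form $u^Tu'$ is
nondegenerate on $E$. On the other hand $u^T(XS+SX)u'=0$ for $u,u'\in E$. By 1)
this means $u^Tu'=(\one^Tu)(\one^Tu')$, so the form has rank at most one on $E$,
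a contradiction.
\end{proof}

\begin{lem}\label{lem:normal}
Let $Z,A$ be square matrices over $\kb$ such that $ZA+AZ+I$ has rank one and $Z$
has distinct eigenvalues $z_j$. Then the pair $(Z,A)$ is conjugate to one with
$Z=\diag(z_j)$ and $A_{jl}=1/(z_j+z_l)$ for $j\ne l$.
\end{lem}

\begin{proof}
Diagonalize $Z$. Then $ZA+AZ+I$ has rank one and ones on the diagonal, so its
entries are of the form $d_j/d_l$. After conjugation by a diagonal matrix it
equals $J$. This says that $(z_j+z_l)A_{jl}=1$ for $j\ne l$.
\end{proof}

\subsection{Some results on invariants}

\begin{lem}\label{lem:sym}
Let $E=F(w_1,\dots,w_m)$ be a field with the $w_j$ distinct. Suppose that
$\Sym_m$ acts on $E$, fixing $F$ and permuting the $w_j$ in the natural way.
Then $E^{\Sym_m}=F(e_1(w),\dots,e_m(w))$.
\end{lem}

\begin{proof}
The field $E$ has degree $m!$ over the left side and at most $m!$ over the right
side, which is contained in the left side.
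\end{proof}

We will often apply this when a second tuple $(v_j)$ is permuted along with
$(w_j)$. In that case we write $v_j=\sum_{i=0}^{m-1}C_iw_j^i$. The $C_i$ are
unique, hence invariant, and we put them into $F$.

\begin{lem}\label{lem:slice}
Let $Y$ be a $G$-variety, $H\subset G$ a closed subgroup scheme and
$\pi\colon Y\to H\backslash G$ an equivariant morphism. Let $\Sigma$ be an
integral, $H$-stable open subscheme of the scheme-theoretic fibre of $\pi$ over
the base point. Then restriction gives an isomorphism $k(Y)^G\simeq
k(\Sigma)^H$.
\end{lem}

\begin{proof}
If $\Sigma'$ is the whole fibre, the action map $\Sigma'\times G\to Y$ is the
pullback of $G\to H\backslash G$, so it is an $H$-torsor. Hence the image $Y_1$
of $\Sigma\times G$ is open and $G$-stable, and the quotient stacks $[\Sigma/H]$
and $[Y_1/G]$ are isomorphic. The domain of definition of a rational function
commutes with flat pullback, so the domain of an invariant function is stable.
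Thus both fields consist of the regular functions on nonempty open substacks of
this stack.
\end{proof}

\section{A determinantal chart for polynomials}\label{sec:chart}

We keep the notation $n,m,h,M(x),\cU$ of the introduction and write
\[
M(x)=x^2Z+xI+A,\qquad Z=\diag(z_j).
\]
We call $(Z,A)$ the \emph{standard pair} of $(z,a)$. By construction
\begin{equation}\label{eq:comm}
ZA+AZ=I+J,\qquad ZM(x)+M(x)Z=I+J.
\end{equation}
Put $P=P_{z,a}$, and let $P_j$ be the $j$-th diagonal entry of $\adj M(x)$.
Since $M'(x)=I$, we have
\begin{equation}\label{eq:der}
P'=\tr\adj M=\sum_jP_j.
\end{equation}
The diagonal entries of $M(x)$ have positive degree and the other entries are
constant. Hence $M(x)^{-1}=O(1/x)$ at infinity, and the same holds for every
principal submatrix. If $n$ is even, then $M(x)^{-1}=O(1/x^2)$. By the Schur
complement formula,
\begin{equation}\label{eq:schur}
P/P_j=z_jx^2+x+a_j+O(1/x).
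\end{equation}

\subsection{Separability}

\begin{lem}\label{lem:sep}
\begin{enumerate}
\item Let $n$ be even, let the $z_j$ be distinct and nonzero, and let
$v\in\kb^m$ be such that the $v_j/z_j$ are distinct. Then
$(z,\lambda^2v)\in\cU$ for all but finitely many $\lambda\in\kb$.
\item For every $n\ge2$ the variety $\cU$ is nonempty.
\end{enumerate}
\end{lem}

\begin{proof}
1) Put $\mu=1/\lambda$, and let $C$ be the off-diagonal part of $A$. Then
\[
\mu^nP(\lambda y)=Q_\mu(y):=\det\bigl(y^2Z+\mu yI+\diag(v)+\mu^2C\bigr).
\]
The leading coefficient of $Q_\mu$ is nonzero and independent of $\mu$. We have
$Q_\mu'=\mu R_\mu$, where $R_\mu$ is the sum of the principal minors of size
$m-1$. At $\mu=0$ the polynomials
\[
Q_0=\prod_j(z_jy^2+v_j),\qquad R_0=\sum_j\prod_{l\ne j}(z_ly^2+v_l)
\]
have no common root. Therefore $Q_\mu$ and $R_\mu$ are coprime for all but
finitely many $\mu$.

2) It remains to treat odd $n$. Here $P_m$ is the polynomial of degree $n-1$
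attached to the pairs $(z_j,a_j)$, $j\le h$. By 1) we may choose these pairs so
that $P_m$ is separable. It is then also separable as a binary form of degree
$n$, with a simple root at $\infty$. Since $P=a_mP_m+P|_{a_m=0}$, the polynomial
$P$ is separable for general $a_m$.
\end{proof}

\subsection{The kernel vectors}

Fix $(z,a)\in\cU$. Let $r_1,\dots,r_n$ be the roots of $P$, and let $X,S$ be as
in Lemma~\ref{lem:S}. By \eqref{eq:der}, $\adj M(r_i)$ has trace
$P'(r_i)\neq0$. So $M(r_i)$ has a one-dimensional kernel, and the residue of
$M(x)^{-1}$ at $r_i$ is a symmetric matrix of rank one and trace one. We can
therefore write
\begin{equation}\label{eq:res}
M(x)^{-1}=\sum_{i=1}^n\frac{u_iu_i^T}{x+r_i},\qquad
\ker M(r_i)=\kb u_i,\qquad u_i^Tu_i=\one^Tu_i=1.
\end{equation}
Let $U$ be the $m\times n$ matrix with columns $u_i$. Let $V$ be the
$n\times n$ matrix formed by the $m$ rows of $U$ followed by the first $h$ rows
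of $UX$.

\begin{lem}\label{lem:V}
The matrix $V$ is invertible. If $n$ is even, then
\[
VX=\begin{pmatrix}0&I\\ Z^{-1}A&Z^{-1}\end{pmatrix}V.
\]
\end{lem}

\begin{proof}
For a vector $u$ with coordinates $u^{(j)}$, the equation $M(r)u=0$ reads
\[
r\cdot ru^{(j)}=z_j^{-1}\bigl(ru^{(j)}+(Au)^{(j)}\bigr)\quad(j\le h),
\]
together with $ru^{(m)}=(Au)^{(m)}$ if $n$ is odd. Hence there is a matrix,
independent of $i$, for which the $i$-th column of $V$ is an eigenvector with
eigenvalue $r_i$. For even $n$ it is the displayed block matrix. The columns of
$V$ are nonzero and the $r_i$ are distinct, so $V$ is invertible.
\end{proof}

The following relation is the main point of the section.

\begin{prop}\label{prop:ZU}
We have $ZU=US$.
\end{prop}

\begin{proof}
Fix $i$. Put $M_i=M(r_i)$ and $w=\sum_{l\ne i}u_l/(r_i+r_l)$, which is the
$i$-th column of $US$. With $\epsilon=x+r_i$ we have
$M(x)=M_i+\epsilon I+\epsilon^2Z$, and by \eqref{eq:res}
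\[
M(x)^{-1}\one=\sum_l\frac{u_l}{x+r_l}
=\epsilon^{-1}u_i+w+\epsilon w'+O(\epsilon^2)
\]
for some vector $w'$. Multiply by $M(x)$ and compare the coefficients of
$\epsilon^0$ and $\epsilon^1$. This gives
\[
M_iw=u_i+\one,\qquad Zu_i+w=M_iw'.
\]
Applying \eqref{eq:comm} to $u_i$ gives $M_iZu_i=u_i+\one$. So the first
equation shows that $Zu_i+w$ lies in $\ker M_i=\kb u_i$. The second shows that
it is orthogonal to $u_i$, because $M_i$ is symmetric. Since $u_i^Tu_i=1$, it is
zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
By Lemma~\ref{lem:sep}, $\cU$ is nonempty. The map $\Phi\colon\cU\to\cP$ is
$\Sym_h$-invariant, because permuting the pairs conjugates $M(x)$. An \'etale
morphism of varieties which is injective on $\kb$-points is an open immersion.
So the first two steps below prove the assertion about $\cU/\Sym_h$.

\emph{The map $\Phi$ is \'etale.} In $dP=\tr(\adj M\cdot dM)$ the off-diagonal
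terms cancel in pairs, because both matrices are symmetric. Hence
\[
\partial P/\partial a_j=P_j\quad(j\le m),\qquad
\partial P/\partial z_j=x^2P_j\quad(j\le h).
\]
The tangent space of $\cP$ at $P$ is the space of polynomials of degree at most
$n$ modulo $P$, and we must show that these $n$ polynomials are independent in
it. As $\kb$ is perfect, a relation can be written
\[
\sum_j(\lambda_j^2+\mu_j^2x^2)P_j\in\kb P,
\]
where $\mu_m=0$ if $n$ is odd. By \eqref{eq:res} we have
$P_j(r_i)=P'(r_i)U_{ji}^2$. Evaluating at $r_i$ and taking square roots, we get
$\sum_j(\lambda_j+\mu_jr_i)U_{ji}=0$ for all $i$. This is a linear relation
among the rows of $V$, so it is trivial by Lemma~\ref{lem:V}.

\emph{Injectivity.} We recover $(z,a)$, up to $\Sym_h$, from the roots $r_i$.
By \eqref{eq:res},
\begin{equation}\label{eq:diag}
P_j/P=\sum_iU_{ji}^2/(x+r_i).
\end{equation}
In particular the $j$-th row of $U$ is nonzero. By Proposition~\ref{prop:ZU} it
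is an eigenvector of $S$ with eigenvalue $z_j$. Since $z_1,\dots,z_h$ are
distinct and nonzero, Lemma~\ref{lem:S}, 2) gives
\[
\det(tI+S)=t^{n-2h}\prod_{j\le h}(t+z_j)^2.
\]
So the roots determine the $z_j$ up to order. By Lemma~\ref{lem:S}, 3) they
determine each row of $U$ up to a scalar, and by \eqref{eq:diag} they determine
$P/P_j$ up to a scalar. In \eqref{eq:schur} the coefficient of $x$ is $1$. This
fixes the scalar, and then $a_j$ is the constant term.

\emph{The formula for even $n$.} By \eqref{eq:res}, $U\one=\sum_iu_i$ is the
coefficient of $1/x$ in $M(x)^{-1}\one$, so it vanishes. Using
Lemma~\ref{lem:S}, 1) and Proposition~\ref{prop:ZU} we get
\[
UXS=U(SX+I+J)=ZUX+U,
\qquad\text{hence}\qquad
VS=\begin{pmatrix}Z&0\\ I&Z\end{pmatrix}V.
\]
Together with Lemma~\ref{lem:V} this gives
\[
V(XS)V^{-1}=\begin{pmatrix}I&Z\\ Z^{-1}AZ+Z^{-1}&I\end{pmatrix}.
\]
By Lemma~\ref{lem:S}, 1) and the congruence $\binom{2m}2\equiv m\pmod2$,
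\[
\Ber(P)=\sigma_2(XS)=\binom{2m}2+\tr(AZ+I)=\tr(AZ)=\sum_jz_ja_j.
\]

\emph{The formula for odd $n$.} Replace $z_m=0$ by an indeterminate $t$. We
obtain a polynomial $\widetilde P$ of degree $n+1$ over $\kb[[t]]$ which reduces
to $P$. By Hensel's lemma it has $n$ roots in $\kb[[t]]$ lifting the $r_i$, and
its last root has a pole. In particular it is separable. The terms of
$\Ber(\widetilde P)$ involving the last root vanish at $t=0$, so
$\Ber(\widetilde P)$ reduces to $\Ber(P)$. Now apply the even case over the
field $\kb((t))$ and set $t=0$.
\end{proof}

\subsection{Rationality}

\begin{proof}[Proof of Theorem~\ref{A}, 1) and 3)]
Put $b_i=\sum_{j\le h}z_j^ia_j$ for $1\le i\le h$. These functions are
$\Sym_h$-invariant. The matrix $(z_j^i)$ is invertible, so $a_1,\dots,a_h$ lie
in $k(z,b_1,\dots,b_h)$. By Theorem~\ref{B} and Lemma~\ref{lem:sym}, the field
$L_n^{\Sym_n}=k(\cP)$ is generated by the $n$ elements
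\[
e_1(z),\dots,e_h(z),\quad b_1,\dots,b_h,\quad
\text{and also $a_m$ if $n$ is odd.}
\]
Moreover $\Ber(P)=b_1$. By Lemma~\ref{lem:ber}, $L_n^{\Alt_n}$ is obtained by
adjoining $\theta$ with $\theta^2+\theta=b_1$. So it is generated by the same
list with $\theta$ in place of $b_1$. It has transcendence degree $n$, and 1)
follows.

For $n\ge3$ the group $\Alt_n$ is transitive, so its permutation representation
is a faithful subrepresentation of the regular one. In this situation the
no-name lemma, in the form \cite[Theorem~1]{HK}, says that $k(\Alt_n)$ is
rational over $L_n^{\Alt_n}$. Finally, Kang and Plans \cite{KP} prove that if
$k$ has characteristic $p$ and $\Pi\to\Pi'$ is a surjection of finite groups
with kernel of order $p$, then $k(\Pi)$ is rational over $k(\Pi')$. Assertion 3)
follows by induction on the order of the central subgroup.
\end{proof}

\section{The field of cross-ratios}\label{sec:cross}

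In this section $n=2m\ge6$, and $\Gamma$ is $\Alt_n$ or $\Sym_n$. We use the
following functions on $\cU$:
\[
\bar z=\sum_jz_j=\tr Z,\qquad \bar a=\sum_ja_j=\tr A,\qquad b=\sum_jz_ja_j.
\]
Let $W=\cU$ if $\Gamma=\Sym_n$, and let $W$ be the cover $\theta^2+\theta=b$ of
$\cU$ if $\Gamma=\Alt_n$. By Theorem~\ref{B} and Lemma~\ref{lem:ber},
$W/\Sym_m$ is an open subscheme of $Y_\Gamma$.

\subsection{The action of the projective group}

For $g$ as in Section~\ref{sec:not}, put $\Delta=\alpha\delta+\beta\gamma$.
Substituting $g$ in the homogeneous matrix $x^2Z+xyI+y^2A$ gives
$\Delta\cdot(x^2Z'+xyI+y^2A')$, where
\begin{equation}\label{eq:act}
Z'=\frac{\alpha^2Z+\alpha\gamma I+\gamma^2A}{\Delta},\qquad
A'=\frac{\beta^2Z+\beta\delta I+\delta^2A}{\Delta}.
\end{equation}
Since $\alpha^2\delta^2+\beta^2\gamma^2=\Delta^2$, we have $Z'A'+A'Z'=I+J$. On a
dense open subset of $\cU\times G$ the eigenvalues of $Z'$ are distinct and
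nonzero. There Lemma~\ref{lem:normal} shows that $P_{z,a}\cdot g$ lies in
$\cU/\Sym_m$, and that its standard pair is conjugate to $(Z',A')$.

Let $G$ act on $\PP^1$ through
\begin{equation}\label{eq:twist}
\ell_1'=\frac{\alpha^2\ell_1+\gamma^2\ell_2}{\Delta},\qquad
\ell_2'=\frac{\beta^2\ell_1+\delta^2\ell_2}{\Delta}.
\end{equation}
This action is transitive, and the stabilizer of $[0:1]$ is the subgroup scheme
$H\subset G$ defined by $\gamma^2=0$. Thus $H\backslash G\simeq\PP^1$. The
reduced subgroup of $H$ is the Borel subgroup $B$ defined by $\gamma=0$. An open
subscheme of an $H$-scheme is $H$-stable as soon as it is $B$-stable.

\begin{lem}\label{lem:H}
The open subscheme $W/\Sym_m$ of $Y_\Gamma$ is $H$-stable, and the action is
induced by an action of $H$ on $W$ which commutes with $\Sym_m$. As a scheme,
$H$ is the product of three subgroups, which act on $W$ as follows. The formulas
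for $\theta$ apply when $\Gamma=\Alt_n$.
\begin{enumerate}
\item A torus $\mathbb{G}_m$, for which $z_j$, $a_j$, $\theta$ have weights
$1$, $-1$, $0$.
\item A group $\mathbb{G}_a$, whose element $\tau$ fixes $z_j$ and acts by
\[
a_j\mapsto a_j+\tau^2z_j+\tau,\qquad\theta\mapsto\theta+\tau\bar z.
\]
\item An infinitesimal group of order two, acting through the derivation $D$
with $Dz_j=1$, $Da_j=0$ and $D\theta=Db=\bar a$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $g$ be a point of $H$ with values in any $k$-algebra. Then
$\Delta^2=\alpha^2\delta^2$, so $\alpha$ and $\delta$ are units. In
\eqref{eq:act} the matrix $Z'$ is diagonal with invertible entries $z_j'$, and
$(z_j'+z_l')A'_{jl}=\alpha^2\delta^2/\Delta^2=1$ for $j\neq l$. So $(Z',A')$ is
itself a standard pair. This defines an action on $\cU$ compatible with the one
on $\cP$, and hence an action on $W=\cU\times_{\cP}Y_\Gamma$.

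Since $\alpha$ is a unit, $g$ is uniquely a product of matrices of the forms
\[
\begin{pmatrix}1&0\\ \epsilon&1\end{pmatrix}\ (\epsilon^2=0),\qquad
\begin{pmatrix}t&0\\0&1\end{pmatrix},\qquad
\begin{pmatrix}1&\tau\\0&1\end{pmatrix}.
\]
The formulas for $z_j$ and $a_j$ are special cases of \eqref{eq:act}. Those for
$\theta$ are compatible with $\theta^2+\theta=b$ and are trivial at the
identity. As the cover is \'etale and the three groups are connected, this
characterizes them.
\end{proof}

\begin{defn}
A \emph{covariant} is a pair $\ell=(\ell_1,\ell_2)$ of polynomial functions of
two $m\times m$ matrices $Z,A$ which are invariant under simultaneous
conjugation and transform by \eqref{eq:twist} under the substitution
\eqref{eq:act}. Evaluating on standard pairs, we regard $\ell_1,\ell_2$ as
functions on $W$.
\end{defn}

\begin{prop}\label{prop:reduce}
Let $\ell$ be a covariant. Let $\Sigma$ be an integral open subscheme of
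$\{\ell_1=0,\ \ell_2\ne0\}\subset W$ which is stable under $B$ and $\Sym_m$. Then
$K_n^\Gamma$ is isomorphic to the field of those elements of $k(\Sigma)$ which
are fixed by $\Sym_m$, $\mathbb{G}_m$ and $\mathbb{G}_a$ and killed by $D$.
\end{prop}

\begin{proof}
By the discussion after \eqref{eq:act}, the rational map
$[\ell_1:\ell_2]\colon Y_\Gamma\dashrightarrow\PP^1=H\backslash G$ is
equivariant. Its domain of definition is $G$-stable, and $\Sigma/\Sym_m$ is an
$H$-stable open subscheme of the fibre over $[0:1]$. Apply
Lemmas~\ref{lem:slice} and~\ref{lem:H}.
\end{proof}

\subsection{The case of even $m$}

\begin{prop}\label{prop:even}
If $m\ge4$ is even, then $K_n^\Gamma$ is rational over $k$.
\end{prop}

\begin{proof}
Scalar matrices have trace zero, so $(\tr Z,\tr A)$ is a covariant. Let
$\Sigma\subset W$ be defined by $\bar z=0$ and $\bar a\ne0$. The hyperplane
$\bar z=0$ contains points with distinct nonzero coordinates, so $\Sigma$ is
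nonempty by Lemma~\ref{lem:sep}. If $\Gamma=\Sym_n$, it is open in a linear
space. If $\Gamma=\Alt_n$, it is an \'etale double cover of that open set, which
is connected because $b$ is a nonzero linear form in $a$. So $\Sigma$ is
integral, of dimension $2m-1$, and Proposition~\ref{prop:reduce} applies.

Put $\varphi=b$ if $\Gamma=\Sym_n$ and $\varphi=\theta$ if $\Gamma=\Alt_n$. On
$\Sigma$ the functions $\bar a$, $b$, $\varphi$ are fixed by $\mathbb{G}_a$.
Moreover $D\bar a=0$ and $D\varphi=\bar a$. Define
\[
w_j=\bar az_j+b,\qquad v_j=a_j/\bar a.
\]
These functions have weight zero and are killed by $D$. We have
$k(\Sigma)=k(\bar a,\varphi,w,v)$ and
\[
\sum_jw_j=0,\qquad\sum_jv_j=1,\qquad\sum_jw_jv_j=b+b=0.
\]

Write $v_j=\sum_{i=0}^{m-1}C_iw_j^i$ and $p_i=p_i(w)$. Since $p_0=p_1=p_2=0$,
the last two relations become
\[
\sum_{i\ge3}C_ip_i=1,\qquad\sum_{i\ge2}C_ip_{i+1}=0.
\]
Here $p_3=\bar a^3e_3(z)\neq0$. So the first relation can be solved for $C_3$
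and the second for $C_2$. By Lemma~\ref{lem:sym},
\[
k(\Sigma)^{\Sym_m}=R(\bar a,\varphi,C_0,C_1),\qquad
R=k\bigl(e_2(w),\dots,e_m(w),C_4,\dots,C_{m-1}\bigr).
\]
We have listed $2m-1$ generators, so they are algebraically independent.

An element $\tau$ of $\mathbb{G}_a$ fixes $w_j$. With $\sigma=\tau/\bar a$, it
sends $v_j$ to $v_j+\sigma^2(w_j+b)+\sigma$. Hence it fixes
$R(\bar a,\varphi)$, adds $\sigma^2$ to $C_1$, and adds $\sigma$ to $C_0+bC_1$.
It follows that the invariants of $\mathbb{G}_a$ form the field
$R(\bar a,\varphi,\psi)$, where
\[
\psi=(C_0+bC_1)^2+C_1.
\]
The torus acts nontrivially on the generator $\bar a$ only, so the invariants of
$B$ form the field $R(\varphi,\psi)$. Finally $D$ kills $R$ and $\psi$, but not
$\varphi$. We conclude that $K_n^\Gamma\simeq R(\varphi^2,\psi)$, which is
rational.
\end{proof}

\subsection{The case of odd $m$}

Now the traces $\bar z=\tr Z$ and $\bar a=\tr A$ transform by the affine
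formulas \eqref{eq:act}, so they do not form a covariant. However, the matrices
\[
Z_0=Z+\bar zI,\qquad A_0=A+\bar aI
\]
transform by the linear formulas \eqref{eq:twist}.

\begin{lem}\label{lem:cov}
Let $m$ be odd and put $N=\bar a^2Z_0^2+Z_0A_0+\bar z^2A_0^2$. Then
$\ell=(\tr NZ_0,\tr NA_0)$ is a covariant.
\end{lem}

\begin{proof}
Let $u,w$ be commuting variables which transform by \eqref{eq:twist}, and put
$d=(\alpha\beta u+\gamma\delta w)/\Delta$. Expanding gives
\[
\bar a'u'+\bar z'w'=\bar au+\bar zw+d,\qquad u'w'=uw+d^2.
\]
So $(\bar au+\bar zw)^2+uw$ is invariant. For matrices it follows that $N$
changes by a scalar multiple of $Z_0A_0+A_0Z_0$. The product of this commutator
with $Z_0$ or with $A_0$ has trace zero. Hence $\ell$ transforms in the same way
as $(Z_0,A_0)$.
\end{proof}

\begin{prop}\label{prop:odd}
If $m\ge3$ is odd, then $K_n^\Gamma$ is rational over $k$.
\end{prop}

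\begin{proof}
\emph{The equation of the slice.} On $\cU$ put
\[
\zeta_j=z_j+\bar z,\qquad c_j=\sum_{l\ne j}\frac1{z_j+z_l},\qquad
\xi_j=a_j+\bar a+c_j,\qquad p_i=p_i(\zeta).
\]
We have $\sum\zeta_j=0$, and $p_3$ is not identically zero. Grouping terms in
pairs gives
\[
\sum_jc_j=0,\qquad\sum_j\zeta_jc_j=\nu:=\binom m2,\qquad
\sum_j\zeta_j^2c_j=(m-1)\sum_j\zeta_j=0.
\]
In particular $\sum\xi_j=0$. The $j$-th diagonal entry of $A_0^2$ is $\xi_j^2$.
For the covariant of Lemma~\ref{lem:cov} we therefore obtain
\begin{equation}\label{eq:l1}
\ell_1=\bar a^2p_3+\sum_j\zeta_j^2\xi_j+\bar z^2\sum_j\zeta_j\xi_j^2,\qquad
b=\sum_j\zeta_j\xi_j+\nu+\bar z\bar a.
\end{equation}

Let $\Sigma\subset W$ be defined by $\ell_1=0$ and $\ell_2p_3\ne0$. It is stable
under $B$ and $\Sym_m$. To see that it is nonempty, choose $z$ with distinct
nonzero coordinates, $\bar z=0$ and $p_3p_5\ne0$. This is possible because
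$p_3$ and $p_5$ do not vanish identically on the hyperplane $\bar z=0$, as one
checks at $(x,y,x+y,0,\dots,0)$. Take $a_j=\lambda^2z_j^2$. Then $\bar a=0$,
$\ell_1=\lambda^2p_4=0$ and
\[
\ell_2=\tr ZA^2=\lambda^4p_5+\sum_jz_jc_j^2.
\]
By Lemma~\ref{lem:sep}, a general $\lambda$ gives a point in the image of
$\Sigma$.

\emph{Coordinates on the slice.} Where $p_3\ne0$, define
\[
\mu=p_3^{-1}\sum_j\zeta_j^2\xi_j,\qquad\omega_j=\xi_j+\mu\zeta_j,\qquad
\kappa=\bar a+\mu\bar z,\qquad\Omega=p_3^{-1}\sum_j\zeta_j\omega_j^2.
\]
Then $(\zeta,\bar z,\omega,\mu,\kappa)$ are coordinates on this open subset of
$\cU$, subject only to
\begin{equation}\label{eq:rel}
\sum_j\zeta_j=\sum_j\omega_j=\sum_j\zeta_j^2\omega_j=0.
\end{equation}
By \eqref{eq:l1} we have $\ell_1/p_3=\mu+\kappa^2+\bar z^2\Omega$. Thus the
equation $\ell_1=0$ just eliminates $\mu$. So the image of $\Sigma$ in $\cU$ is
smooth and integral, with function field $k(\zeta,\bar z,\omega,\kappa)$.

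If $\Gamma=\Alt_n$, put $\eta=\theta+\kappa\bar z$. We have
$\sum\zeta_j\xi_j=\sum\zeta_j\omega_j$ and, on $\Sigma$,
$\bar z\bar a=\kappa\bar z+\kappa^2\bar z^2+\bar z^4\Omega$. So the equation
$\theta^2+\theta=b$ becomes
$\eta^2+\eta=\sum\zeta_j\omega_j+\nu+\bar z^4\Omega$. For either $\Gamma$ set
$s=\bar z^2$ and $y_j=s\omega_j$. The last equation then reads
\begin{equation}\label{eq:eta}
\eta^2+\eta+\nu+p_3^{-1}\sum_j\zeta_jy_j^2=\frac1s\sum_j\zeta_jy_j.
\end{equation}
The vectors $(1)_j$, $(\zeta_j)_j$, $(\zeta_j^2)_j$ are linearly independent, so
\eqref{eq:rel} does not force $\sum\zeta_jy_j$ to vanish. Hence \eqref{eq:eta}
is irreducible over $k(\zeta,y,s,\kappa)$, since its right side has a simple
pole at $s=0$. It remains irreducible after the purely inseparable extension by
$\bar z=\sqrt s$. So $\Sigma$ is integral for both choices of $\Gamma$, and
Proposition~\ref{prop:reduce} applies.

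\emph{Invariants of $\mathbb{G}_a$ and $D$.} An element $\tau$ of
$\mathbb{G}_a$ acts by $\xi_j\mapsto\xi_j+\tau^2\zeta_j$ and
$\bar a\mapsto\bar a+\tau^2\bar z+\tau$. So it fixes $\zeta,\bar z,\omega,\eta$
and adds $\tau$ to $\kappa$. The derivation $D$ kills $\zeta$ and $\omega$, and
$D\bar z=1$. By \eqref{eq:eta} it also kills $\eta$. Thus the elements of
$k(\Sigma)$ which are fixed by $\mathbb{G}_a$ and killed by $D$ form the field
$k(\zeta,y,s)$ if $\Gamma=\Sym_n$, and $k(\zeta,y,s,\eta)$ if $\Gamma=\Alt_n$.
In the second case \eqref{eq:eta} can be solved for $s$. In both cases we obtain
a field
\[
E=k(\zeta,y,\varphi),\qquad\varphi=s\ \text{ or }\ \varphi=\eta,
\]
of transcendence degree $2m-2$.

\emph{Invariants of $\Sym_m$ and $\mathbb{G}_m$.} Write
$y_j=\sum_{i=0}^{m-1}C_i\zeta_j^i$. Since $p_0=1$ and $p_1=p_2=0$, the relations
\eqref{eq:rel} give
\[
C_0=\sum_{i\ge3}C_ip_i,\qquad C_1p_3=\sum_{i\ge2}C_ip_{i+2}.
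\]
By Lemma~\ref{lem:sym}, $E^{\Sym_m}$ is generated by the $2m-2$ elements
\[
e_2(\zeta),\dots,e_m(\zeta),\quad C_2,\dots,C_{m-1},\quad\varphi,
\]
which are therefore algebraically independent. They are homogeneous for the
torus, because $\zeta_j$, $y_j$, $s$, $\eta$ have weights $1$, $1$, $2$, $0$.
Replace the generator $e_3(\zeta)$ by $t=e_3(\zeta)/e_2(\zeta)$, which has
weight one. Then multiply each of the other $2m-3$ generators by the power of
$t$ which makes its weight zero. The resulting elements are algebraically
independent and generate the field of torus invariants. By
Proposition~\ref{prop:reduce}, this field is isomorphic to $K_n^\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}, 2)]
The field $K_4$ is generated by one cross-ratio, so the case $n=4$ follows from
L\"uroth's theorem. For even $n\ge6$ apply Propositions~\ref{prop:even}
and~\ref{prop:odd}.
\end{proof}

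\begin{thebibliography}{KKS78}

\bibitem[Ber76]{Ber}
E.~R. Berlekamp.
An analog to the discriminant over fields of characteristic two.
\emph{J. Algebra}, 38:315--317, 1976.

\bibitem[BK85]{BK}
F.~A. Bogomolov and P.~I. Katsylo.
Rationality of some quotient varieties.
\emph{Mat. Sb.}, 126(168):584--589, 1985.

\bibitem[HK95]{HK}
M.~Hajja and M.-c. Kang.
Some actions of symmetric groups.
\emph{J. Algebra}, 177:511--535, 1995.

\bibitem[KKS78]{KKS}
D.~Kazhdan, B.~Kostant, and S.~Sternberg.
Hamiltonian group actions and dynamical systems of Calogero type.
\emph{Comm. Pure Appl. Math.}, 31:481--507, 1978.

\bibitem[KP09]{KP}
M.-c. Kang and B.~Plans.
Reduction theorems for Noether's problem.
\emph{Proc. Amer. Math. Soc.}, 137:1867--1874, 2009.

\bibitem[Mae89]{Mae}
T.~Maeda.
Noether's problem for $A_5$.
\emph{J. Algebra}, 125:418--430, 1989.

\bibitem[Mes90]{Mes}
J.-F. Mestre.
Extensions r\'eguli\`eres de $\mathbb{Q}(T)$ de groupe de Galois $\widetilde A_n$.
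\emph{J. Algebra}, 131:483--495, 1990.

\bibitem[Noe18]{Noe}
E.~Noether.
Gleichungen mit vorgeschriebener Gruppe.
\emph{Math. Ann.}, 78:221--229, 1918.

\bibitem[NR21]{NR}
T.-T. Nghiem and Z.~Reichstein.
On a rationality problem for fields of cross-ratios II.
\emph{Canad. Math. Bull.}, 64, 2021.

\bibitem[Pla09]{Pla}
B.~Plans.
On Noether's problem for central extensions of symmetric and alternating groups.
\emph{J. Algebra}, 321:3704--3713, 2009.

\bibitem[Rei18]{Rei}
Z.~Reichstein.
On a rationality problem for fields of cross-ratios.
arXiv preprint, 2018.

\bibitem[Tsu17]{Tsu}
H.~Tsunogai.
Toward Noether's problem for the fields of cross-ratios.
\emph{Tokyo J. Math.}, 39:901--922, 2017.

\bibitem[Wil98]{Wil}
G.~Wilson.
Collisions of Calogero--Moser particles and an adelic Grassmannian.
\emph{Invent. Math.}, 133:1--41, 1998.

\end{thebibliography}
\end{document}
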